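\documentclass[a4paper]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{algorithm, algpseudocode}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\height}{ht}
\newcommand{\bdy}{\partial}
\newcommand{\ZZ}{\mathbb{Z}}

\title{The word problem for the mapping class group \\ in real time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every compact surface, a multi-tape Turing machine solves the word problem in the mapping class group in linear time, and in fact in real time.
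\end{abstract}

\noindent\textbf{Mathematics Subject Classification:} 20F10, 57K20, 68Q45

\section{Introduction}

Let $S$ be a compact surface.
Its \emph{mapping class group} $\MCG(S)$ consists of the homeomorphisms of $S$, taken up to isotopy.
Fix a finite generating set.
We ask how long a deterministic multi-tape Turing machine needs to recognise the words of length $n$ that represent the identity.
A machine works in \emph{real time} if it reads its input once, from left to right, and takes a bounded number of steps per letter.

We prove the following.

\begin{theorem}
\label{WordProblem}
The word problem for $\MCG(S)$ can be solved in real time, and so in $O(n)$ time.
\end{theorem}

Since the input must be read, this is optimal.
The best previous bound is due to Bell and Schleimer~\cite[Theorem~1.1]{BS}.
In the same model their algorithm takes $O(M(n)\log^2(n))$ time, where $M(n)$ is the cost of multiplying $n$--bit integers.
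They state this as $O(n\log^3(n))$.
The multiplication algorithm announced in~\cite{OpenAI} lowers the exponent slightly below three, but no multiplication algorithm can take that bound below $n\log^2(n)$.

Our surface is fixed throughout.
The constants of~\cite{BS} are polynomial in $|\chi(S)|$, while the size of our machine is not; see Remark~\ref{Size}.

We deduce Theorem~\ref{WordProblem} from a statement about a single arc.
Suppose that $X$ is an oriented surface with one boundary component, finitely many punctures, and $\chi(X)<0$.
Let $\Mod(X)$ be the group of mapping classes fixing the boundary and the punctures pointwise.
Let $\Lambda$ be the graph dual to an ideal triangulation of $X$.

\begin{theorem}
\label{Tracking}
Suppose that $\gamma$ is an essential simple oriented arc in $X$ with both ends on $\bdy X$.
Suppose that $L$ is a positive integer.
There is a real-time machine which, having read generators $f_1,\ldots,f_n$ of $\Mod(X)$, knows the first $L$ edges of the reduced path in $\Lambda$ representing $f_n\circ\cdots\circ f_1(\gamma)$.
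If the path is shorter, then the machine knows all of it.
\end{theorem}

The proof uses no arithmetic.
We hold $\gamma$ fixed, move the triangulation by flips, and describe $\gamma$ by a word called its \emph{code}.
A flip changes at most four consecutive letters of the code.
These may lie arbitrarily deep in the word, so the difficulty is to reach them in bounded time.
We colour the letters by subspaces of a finite homology group, so that every change happens at the first occurrence of a colour.
We then show that such changes can be made in bounded time, using one stack for each set of colours.

\subsection{Reduction to a special case}

Real-time solutions pass to finitely generated subgroups, by substituting words for generators.
They pass to finite direct products, by running machines side by side.
They pass to finite-index overgroups, by remembering the current coset and rewriting in Schreier generators.
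Free groups have such solutions, using one stack.

So we may take $S$ to be connected.
If $\chi(S)\geq 0$ then $\MCG(S)$ is finite or virtually free, and we are done.
If $\chi(S)<0$ and $S$ is non-orientable, then taking orientation-preserving lifts embeds $\MCG(S)$ in the mapping class group of the orientation double cover.
Indeed, an automorphism of $\pi_1(S)$ that restricts to a conjugation on a subgroup of index two is inner, as square roots are unique; also, homotopic homeomorphisms of $S$ are isotopic~\cite{Epstein}.

From now on $S$ is connected and oriented, with $\chi(S)<0$.
We work in the finite-index subgroup $\Mod(S)$ of classes that preserve the orientation and each boundary component.

\subsection{Corollaries}

\begin{remark}
The mapping class group relative to the boundary embeds in the mapping class group of the surface obtained by gluing a pair of pants to each boundary component.
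So it also has a real-time word problem.
In particular this holds for the braid group $B_r$, for each fixed $r$.
\end{remark}

\begin{remark}
The orders of the torsion elements of $\MCG(S)$ have a common multiple $k$.
Applying Theorem~\ref{WordProblem} to the $k^{\text{th}}$ power of a word decides, in $O(n)$ time, whether it has finite order.
\end{remark}

\subsection{History and other work}

Quadratic-time solutions go back to Dehn~\cite{Dehn}.
Later ones include Mosher's automatic structure~\cite{Mosher} and Dynnikov's algorithm~\cite{Dynnikov}.
Farb~\cite[Question~3.1]{Farb} asked for a subquadratic solution, and Bell and Schleimer gave one by adapting the half-GCD algorithm to train tracks.
Their paper contains a fuller history.
Holt~\cite{Holt} proved that hyperbolic groups have real-time word problem; see also~\cite{HoltRees}.

We borrow several ideas.
Our code is a compressed form of Mosher's combing of a triangulation along an arc~\cite{Mosher, MosherGuide}.
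The compression resembles Zorich's acceleration of Rauzy induction~\cite{Zorich}.
The two behaviours of a flip in Section~\ref{Sec:Flipping} correspond to Mosher's commutator and pentagon relators.
Like Mosher, we handle closed surfaces by using geodesics to choose a base point.
The nested blocks of Section~\ref{Sec:Editing} are modelled on Simon's factorisation forests~\cite{Simon}.
The use of separate stacks to reach past irrelevant letters appears in the pilings of Crisp, Godelle, and Wiest~\cite{CGW}.

\section{Background}

\subsection{Machines}

Our machines have a finite \emph{control} and finitely many stacks.
Each stack may be stored on its own tape.
A machine \emph{knows} a piece of information if that information is determined by the state of its control.
Any function between finite sets can be built into the control.

Generating sets are finite and symmetric.
The input $f_1,\ldots,f_n$ denotes the composition $f_n\circ\cdots\circ f_1$.
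For the word problem, the opposite convention reduces to this one by inverting each letter.

A \emph{summary} on a finite alphabet $\Sigma$ is a homomorphism $\mu$ from $\Sigma^*$ to a finite monoid.
Given finitely many finite automata, there is a summary that records the action of a word on all of their states.

\subsection{Triangulations}

Remove one point from the boundary of $X$ and treat it as an ideal vertex, along with the punctures.
So $\bdy X$ is now an open interval.
It is an edge of every ideal triangulation, and it serves as the base point of $\pi_1(X)$.
The dual graph has a vertex in each triangle and one further vertex, of valence one, on $\bdy X$.

An edge lying between two distinct triangles is a diagonal of a quadrilateral.
A \emph{flip} replaces it by the other diagonal.
Up to isotopy, any two ideal triangulations are joined by a sequence of flips; see~\cite{Hatcher} or~\cite[Proposition~3.8]{FST}.
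We treat the sides of a triangle or quadrilateral as distinct even when they are identified in $X$.

A simple arc is \emph{normal} if each of its segments in a triangle joins two different sides.
Every essential simple arc is isotopic to a normal one, and a normal arc follows its reduced path in the dual graph.

\section{Arcs, winding, and base points}
\label{Sec:Reduction}

Here we deduce Theorem~\ref{WordProblem} from Theorem~\ref{Tracking}.
In each case $\Mod(S)$ is a quotient of some $\Mod(X)$.
We lift the input, and after each letter we correct the lift by a bounded element of the kernel.

\subsection{Winding}

Let $c\in\pi_1(X)$ be the boundary loop.
Let $t\in\Mod(X)$ be the boundary twist, with $t(\delta)=c\delta c^{-1}$.
Suppose that $\delta\in\pi_1(X)-\langle c\rangle$.
Define $\wind(\delta)$ to be the signed number of complete circuits of the boundary with which the reduced path of $\delta$ begins, after its first edge.

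\begin{lemma}
\label{Winding}
There are constants $W$ and $W_f$, for $f\in\Mod(X)$, so that
\[
|\wind(t^j\delta)-\wind(\delta)-j|\leq W
\quad\text{and}\quad
|\wind(f\delta)-\wind(\delta)|\leq W_f
\]
for all $j \in \ZZ$ and all $\delta\notin\langle c\rangle$.
\end{lemma}

\begin{proof}
Let $\ell$ be the axis of $c$ in the universal cover of $\Lambda$, a tree.
Since $c$ is not a proper power, $\delta\ell\neq\ell$.
Distinct translates of $\ell$ have uniformly bounded overlap, and the lifted path of $\delta$ ends next to $\delta\ell$.
So, up to a bounded error, $\wind(\delta)$ is the position of the projection of $\delta\ell$ to $\ell$, in units of the translation length of $c$.

Applying $t^j$ replaces $\delta\ell$ by $c^j\delta\ell$.
This gives the first bound.
The class $f$ induces a quasi-isometry of the tree which commutes with $c$ and takes $\delta\ell$ uniformly close to $f(\delta)\ell$.
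Quasi-isometries of trees coarsely preserve projections.
This gives the second.
\end{proof}

\subsection{Surfaces with boundary}

Suppose that $\bdy S$ is non-empty.
Form $X$ by replacing all but one of the boundary components by punctures.
Then $\Mod(S)=\Mod(X)/\langle t\rangle$.
Choose simple arcs $\gamma_1,\ldots,\gamma_r$ generating $\pi_1(X)$, with $\gamma_1\notin\langle c\rangle$.
Enlarge $W$ so that $|\wind(\gamma_1)|\leq W$.

We run the machine of Theorem~\ref{Tracking} for each $\gamma_i$, all on the same sequence of generators.
Let $\phi$ be the product of that sequence so far.
We maintain the bound $|\wind(\phi\gamma_1)|\leq W$.
Given an input letter, apply a fixed lift $f$ of it.
The new winding $j$ has $|j|\leq W+W_f$, so it is known if $L$ is large.
Applying $t^{-j}$ restores the bound.

The input read so far is trivial if and only if $\phi=t^j$ for some $j$.
By Lemma~\ref{Winding} such a $j$ has $|j|\leq 3W$.
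Since $\Mod(X)$ acts faithfully on $\pi_1(X)$, it suffices to compare $(\phi\gamma_i)_i$ with finitely many fixed tuples $(t^j\gamma_i)_i$.
If $L$ is large then the control can do this.

\subsection{Closed surfaces}

Suppose that $S$ is closed.
Fix a hyperbolic metric and a point $o$.
Form $X$ by removing a small disc about $o$.
Write $[\delta]$ for the image in $\pi_1(S)$ of $\delta\in\pi_1(X)$.
The map $\Mod(X)\to\Mod(S)$ is onto.
Its kernel $N$ contains $t$ and, for each $g\in\pi_1(S)$, a point-push $P_g$ with $[P_g\delta]=g[\delta]g^{-1}$; see~\cite[Section~4.2]{FM}.

Fix a simple arc $\gamma$ with $[\gamma]\neq 1$.
Suppose that $\delta$ lies in its $\Mod(X)$--orbit.
Repeat the reduced path of $\delta$ in both directions and lift the result to $\mathbb{H}^2$, through a fixed lift $\tilde o$ of the base vertex.
We call this the \emph{line} of $\delta$.

\begin{definition}
An edge path in $\mathbb{H}^2$ is \emph{$C$--taut} if every subpath with $k$ edges has its ends at least $k/C-C$ apart.
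The arc $\delta$ is \emph{$C$--taut} if its line is.
It is \emph{$C$--central} if $|\wind(\delta)|\leq C$ and the axis of $[\delta]$ passes within $C$ of $\tilde o$.
\end{definition}

We use two observations.
\begin{itemize}
\item[(T1)] A $C$--taut arc is $C'$--central, with $C'$ depending only on $C$.
This follows from the stability of quasi-geodesics~\cite[III.H.1.7]{BH}, and because a circuit of the boundary lifts to a closed path.
\item[(T2)] If $\delta$ is $C$--taut then $f\delta$ is $C'$--taut, with $C'$ depending only on $C$ and $f$.
This is because $f$ induces a quasi-isometry of the preimage of $\Lambda$ in $\mathbb{H}^2$, and cancelling backtracks preserves tautness.
\end{itemize}

\begin{lemma}
\label{Correct}
There is a constant $C_0$ with the following property.
For every $C$ there is a finite set $N_C\subset N$ so that, if $\delta$ is $C$--central, then $k\delta$ is $C_0$--taut for some $k\in N_C$.
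\end{lemma}

\begin{proof}
The axis of $[\delta]$ covers a simple closed geodesic.
Let $z \in S$ be the image of the point of the axis nearest to $\tilde o$.
Drag $z$ to $o$ along a shortest path.
As $S$ is compact, we may arrange that the resulting homeomorphism is uniformly bi-Lipschitz, and is isometric on a disc of fixed radius about $z$.
It takes the geodesic to a simple loop based at $o$.

Open up $o$ by a radial stretch inside that disc, to obtain $X$.
A chord of the disc turns through an angle of at most $\pi$ about $o$.
So each unit subarc of the geodesic still has bounded length in $X$.
Join the two ends to the ends of $\gamma$ by disjoint paths of bounded length in a collar.
This gives a simple arc $\delta_0$.
Pushing $\delta_0$ into $\Lambda$ and cancelling backtracks shows that its line is $C_0$--taut, with $C_0$ independent of $\delta$ and $C$.

By construction $[\delta_0]=[P_g\delta]$, where $g$ lies in a finite set depending only on $C$.
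Essential simple loops which are homotopic relative to their base point are ambient isotopic relative to it~\cite[Theorem~4.1]{Epstein}.
Thus $\delta_0=t^jP_g\delta$ for some $j$.
Finally, (T1) and Lemma~\ref{Winding} bound $|j|$ in terms of $C$.
\end{proof}

We say that $\delta$ \emph{passes the $L$--test} if the subpath of its line having $L$ edges on each side of $\tilde o$ is $C_0$--taut.

\begin{lemma}
\label{Test}
There is a constant $C_1$ with the following property.
For every $C$, and all $L$ large in terms of $C$, any $C$--taut arc that passes the $L$--test is $C_1$--central.
\end{lemma}

\begin{proof}
For large $L$ the test bounds the winding in terms of $C_0$.
The ends of the tested subpath lie near the axis, in terms of $C$, and at least $L/C_0-C_0$ from $\tilde o$.
The geodesic between them has a point near $\tilde o$, in terms of $C_0$ alone.
For large $L$ this point is far from both ends, so it is within distance one of the axis.
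\end{proof}

Enlarge $C_1$ so that $\gamma$ is $C_1$--central.
By Lemma~\ref{Correct} and (T2), all $C_1$--central arcs are uniformly taut.
So there are constants $C_2$ and $C_3$ such that, for any $C_1$--central $\delta$ and any lifted generator $f$, the arc $f\delta$ is $C_2$--central and $kf\delta$ is $C_3$--taut for all $k\in N_{C_2}$.
Choose $L$ large in terms of $C_3$.

We run the machines of Theorem~\ref{Tracking} for $\gamma$ and for its reverse.
Together they know whether the current arc $\delta$ passes the $L$--test.
Given an input letter, apply its lift.
Then try the elements of $N_{C_2}$ in turn, undoing each one that fails the test.
By Lemma~\ref{Correct} one of them passes.
By Lemma~\ref{Test} the result is again $C_1$--central.
This takes bounded time.

Since $\delta$ is uniformly taut, if $[\delta]$ is conjugate to $[\gamma]$ then its reduced path has bounded length.
So, for large $L$, the control knows whether the input read so far fixes the oriented closed curve given by $\gamma$.

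We do this for each curve of a finite filling family.
We also keep the action on $H_1(S;\ZZ/3)$ in the control.
The stabiliser of a filling family is finite, and the kernel of this action is torsion-free~\cite[Proposition~2.8 and Theorem~6.9]{FM}.
So the control knows whether the input is trivial.

It remains to prove Theorem~\ref{Tracking}.

\section{Codes}

\subsection{Cores and strips}

Suppose that $\gamma$ is normal with respect to a triangulation $T$.
Any collection of disjoint normal segments cuts a triangle into one \emph{core}, which meets all three sides, and some \emph{strips}, each meeting two sides.

Cut along all of $\gamma$ and choose a \emph{centre} in the interior of each core.
The initial point of $\gamma$ divides $\bdy X$ into two \emph{halves}; choose a centre on each of these as well.
Let $Z$ be the set of centres, and set
\[
H = H_1(X,Z;\ZZ/2).
\]
The arc $\gamma$ and the set $Z$ never move again.
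A triangulation is \emph{adapted} if $\gamma$ is normal and each core contains exactly one centre.

Suppose that $T$ is adapted.
A \emph{port} is a side of a triangle or a half of $\bdy X$.
A segment of $\gamma$ \emph{turns left} if it has the centre of its triangle on its right; otherwise it \emph{turns right}.

We now draw $\gamma$ one segment at a time.
Cores and strips are taken with respect to the part drawn so far, and we identify the sides of a triangle with those of its core.
A segment is a \emph{visit} if, when drawn, it runs through a core.
The \emph{moments} are the start of $\gamma$ and the ends of the visits.

\subsection{States}

Fix a moment.
The strips join end to end to form \emph{chains}; we allow chains with no strips.
One chain leaves each port.
Three chains leave the tip of the drawn arc: one ahead of it, and one behind it on each side.

After a visit, the chain behind the tip on the side of the centre has no strips.
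It ends at the \emph{current port} $p$, through which the visit left the core.
The other chain behind the tip is the \emph{tail}.
The tail is not also the chain ahead, as then $\gamma$ would spiral through strips forever.
So the tail ends at a port $d$, and the chain ahead ends at a port $q$.
The \emph{current side} is the direction in which the visit turned.
At the first moment we take $p$ and $d$ to be the right and left halves of $\bdy X$, and the current side to be left.

A \emph{corridor} is a chain between two ports.
We also count the route from $p$, past the tip, to $q$ as a corridor; this is the \emph{current corridor}.
So the corridors pair up all of the ports except $d$.
Each corridor gives a path between centres, and so a class in $H$.
The tail also gives a class: follow it from the centre at $d$ to the tip, and then go to the centre at $p$.

\begin{definition}
The \emph{state} at a moment consists of the cyclically ordered triples of ports belonging to the triangles, the pairing of ports, the ports $p$ and $d$, the current side, and the classes of the corridors and of the tail.
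There are two operations on states.
\begin{itemize}
\item A \emph{step} adds the class of the current corridor to that of the tail.
It then replaces $p$ by the port reached by entering at $q$ and turning to the current side.
\item A \emph{switch} replaces the corridor $\{p,q\}$ by $\{d,q\}$, and adds the class of the tail to the class of this corridor.
It then exchanges $p$ and $d$, and reverses the current side.
\end{itemize}
\end{definition}

There are finitely many states.
Note that switching twice does nothing.

\begin{lemma}
\label{Evolve}
If the next visit turns to the current side, then the state at the next moment is obtained by a step.
Otherwise it is obtained by a switch followed by a step.
The classes of the corridors and the tail always form a basis of $H$.
\end{lemma}

\begin{proof}
The arc runs along the chain ahead and slices it lengthwise.
The two slices extend the chains coming from $p$ and from $d$.
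The arc then enters a core at $q$.
The slice on the side of the centre ends at $q$.
The other slice continues through the strip just cut off, and becomes the tail.
So $q$ is joined to $p$ if the turn is to the current side, and is joined to $d$ otherwise.
Concatenating paths gives the stated classes.

At the first moment the corridors and the tail are the edges of a spine of $X$ with vertex set $Z$.
So they form a basis.
Both operations change the basis by an elementary transformation.
\end{proof}

We call a moment a \emph{switch} if a switch is performed there.
We regard $\gamma$ as followed by a left turn; so the last moment is a switch exactly when its side is right.
The steps that follow a switch, up to the next switch or the last moment, form a \emph{run}.
A moment reached during a run is a \emph{lap} if its current port is the one with which the run began.
A moment may be both a lap and a switch.

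Within a run the pairing and the side are constant, so a step acts injectively on ports.
Thus the first port to recur is the one with which the run began.
Before the first switch no port recurs, as no step leads to a half of $\bdy X$.

\subsection{Colours and letters}

The \emph{colour} of a moment is the subspace of $H$ spanned by the corridors after a switch is applied to its state.
We define this whether or not the moment is a switch.
Lemma~\ref{Evolve} gives the following.

\begin{lemma}
\label{Colour}
The colour of a moment omits the class of the current corridor.
It contains the class of every other corridor. \qed
\end{lemma}

\begin{definition}
Name the ports by the elements of a fixed finite set.
A \emph{code} for $T$ is a word obtained by going through the moments in order, as follows.
\begin{itemize}
\item At a lap, write a \emph{lap letter}.
This records only a colour: that of the switch which began the run.
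\item Then, at a switch, write a \emph{switch letter}.
This records the colour of the moment, the name of the current port, and a permutation.
The permutation may be chosen freely; it renames the ports from just after the switch onwards.
\end{itemize}
\end{definition}

The letters form a finite alphabet $\Sigma$.
A finite automaton, started at the initial state of $T$, recovers the state after each letter.
On reading a lap letter, it steps until the current port returns.
On reading a switch letter, it takes as few steps as possible to reach the named port, then switches and renames.

\begin{lemma}
\label{Prefix}
The initial state and the first $2L+2$ letters of a code (or the whole code, if it is shorter) determine the first $L$ segments of $\gamma$.
\end{lemma}

\begin{proof}
Each moment gives at most two letters.
So these data determine the turns of the first $L$ visits.
A segment that is not a visit runs through a strip, so it is determined by the earlier segments.
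\end{proof}

\section{Flipping}
\label{Sec:Flipping}

\subsection{Edits}

Write $\col(w)$ for the set of colours occurring in a word $w$.
Suppose that $A$ is a non-empty set of colours.
An \emph{$A$--stretch} of $w$ is a maximal non-empty factor all of whose colours lie in $A$.

A flip may insert or delete a letter at the far end of a long stretch.
The next definition identifies such letters, so that we can show that these changes do not accumulate.
It is used only in the proofs; the machine never computes it.

\begin{definition}
A switch letter $z$ of a code is \emph{$A$--loose} if
\begin{itemize}
\item its colour lies in $A$,
\item the next letter $y$ is a switch letter, and
\item no moment after that of $z$, up to and including that of $y$, has its colour in $A$.
\end{itemize}
Such a letter is the last letter of an $A$--stretch.
The \emph{trunk} $F^\circ$ of an $A$--stretch $F$ is the result of removing its $A$--loose letter, if it has one.
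\end{definition}

\begin{definition}
Two codes $w$ and $w'$ differ by an \emph{edit} if they factor as
\[
w = u\,x\,v\,u' \quad\text{and}\quad w' = u\,x'v'u'
\]
where the following hold.
\begin{itemize}
\item[(E1)] We have $|x|,|x'|\leq 1$ and $1\leq|v|,|v'|\leq 3$.
\item[(E2)] No colour of $v$ or $v'$ occurs in $u$.
The last letters of $v$ and $v'$ have the same colour.
\item[(E3)] For every $A$, the same letters of $u'$ are $A$--loose in $w$ and in $w'$.
\item[(E4)] For every $A\subseteq\col(u)$, the same letters of $u$ are $A$--loose in $w$ and in $w'$.
Also, a letter of $x$ or $x'$ with colour in $A$ is $A$--loose.
\end{itemize}
We also allow the \emph{trivial edit}: here $w=w'$, with the same $A$--loose letters for every $A\subseteq\col(w)$.
\end{definition}

\subsection{Adapted flips}

Suppose that $T$ is adapted, and that its edge $e$ is the diagonal of a quadrilateral $Q$.
A \emph{pass} is a segment of $\gamma$ crossing $Q$.
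It is a \emph{corner pass} if it joins adjacent sides and a \emph{through pass} if it joins opposite sides.
Since $\gamma$ is simple, we may label the sides $E_1,\ldots,E_4$, in cyclic order, so that all through passes join $E_1$ and $E_3$.

If there is a through pass, then exactly two components of $Q-\gamma$ meet three sides.
We call these $R_2$ and $R_4$, with $R_i$ meeting $E_i$.
Each is the union of a core and a strip, and so contains one centre.
Draw the other diagonal $e'$ to cross each pass at most once.
It too divides each $R_i$ into a core and a strip, and we route it to leave the centre in the core.
If there is no through pass, then draw an auxiliary one through the two cores, separating the centres, and proceed in the same way.

This gives an adapted triangulation $T'$.
The dual edges of $e$ and $e'$ both join the two centres inside $Q$.
So they have the same class $\eta\in H$.
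We give the two ports at $e'$ the names of those at $e$; all other ports keep their names.

\begin{remark}
\label{Initial}
The sides $E_2$ and $E_4$ keep their centres, while $E_1$ and $E_3$ exchange theirs.
So we obtain the initial state of $T'$ from that of $T$ by regrouping six ports and adding $\eta$ to the corridor at $E_1$ and to the corridor at $E_3$.
The pair $\{E_1,E_3\}$ is determined by whether a through pass turns left and then right, or right and then left.
If there is no through pass then we may choose either pair.
\end{remark}

\begin{proposition}
\label{Flip}
Suppose that $w$ is a code for $T$.
Then there is a code $w'$ for $T'$ that differs from $w$ by an edit.
If there is no through pass, then the edit is trivial and every colour in $w$ contains $\eta$.
Otherwise, the first letter of $v$ is the first letter of $w$ whose colour omits $\eta$.
\end{proposition}

\begin{proof}
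We draw $\gamma$ in both triangulations at once.
Outside of $Q$ the visits and their turns agree.

\medskip\noindent\emph{Before the first through pass.}
The passes drawn so far leave one component of $Q$ that meets all four sides.
It is the union of the two cores.
Their ports on the diagonal are joined by a corridor of class $\eta$.
A corner pass that avoids this component gives no visit.
A corner pass that runs through it gives one or two visits.
These all turn the same way, and that way is the same for $T$ and $T'$.
We call a moment between two visits of one such pass \emph{inner}.

The remaining moments are the same for $T$ and $T'$.
Use the same permutations in both codes.
Then at each of these moments the two states have the same pairing, ports $p$ and $d$, and side.
Their classes agree modulo $\eta$.
By Lemma~\ref{Colour} both colours contain $\eta$, so they are equal.

By the same lemma, the colour of an inner moment omits $\eta$.
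An inner moment is not a switch.
Nor is it a lap: a run begins with a port that was previously unpaired, while the ports on the diagonal have always been paired.
So the two codes agree up to this point.

If there is no through pass then $w'=w$.
Every colour in $\col(w)$ contains $\eta$, so for $A\subseteq\col(w)$ the inner moments have no effect on which letters are $A$--loose.
Thus the edit is trivial.

\medskip\noindent\emph{The first through pass.}
This gives two visits, with opposite turns.
The order of the two turns in $T'$ is the reverse of that in $T$.
Let $m_0$ be the last moment before the pass, let $m_1$ be the moment between its two visits, and let $m_2$ be the moment at its end.

Let $u$ be the common code up to $m_0$, including any lap letter at $m_0$ but excluding any switch letter there.
The moment $m_0$ is a switch for exactly one of $T$ and $T'$.
Let $x$ and $x'$ be the switch letters at $m_0$; so one of these is empty.
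All colours in $u$, $x$, and $x'$ contain $\eta$.

For both triangulations $m_1$ is a switch.
As with inner moments, it is not a lap and its colour omits $\eta$.

From $m_2$ onwards the drawn passes leave two components $R_2$ and $R_4$ that meet three sides.
We identify the ports of the core in $R_i$ with the three sides of $R_i$.
This matches the ports of $T$ with those of $T'$, preserving cyclic orders.
At $m_2$ the two chains behind the tip lead to $R_2$ and to $R_4$.
One ends at $p$ and the other at $d$, and these roles are exchanged between $T$ and $T'$.
All other chains agree.
So, under the matching, the two states at $m_2$ differ by a switch.

\medskip\noindent\emph{After the first through pass.}
A later pass gives one visit if it runs through the current $R_2$ or $R_4$, and gives none otherwise.
Its turn depends only on the side on which it passes the centre.
So the later turns agree for $T$ and $T'$.

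Thus $m_2$ is a switch for exactly one of the two triangulations.
After this switch they have a common state $s$.
By Lemma~\ref{Evolve} all later states, and the colours of all later moments, agree.
Let $\kappa$ be the span of the corridors of $s$.
In the triangulation where $m_2$ is not a switch, $\kappa$ is the colour of $m_1$.
So $\kappa$ omits $\eta$.

Suppose that the run through $s$ continues for $k$ steps beyond $s$.
In one triangulation this run begins at $s$; in the other it begins one step earlier.
If the orbit of the current port under stepping has period $r$, then the numbers of laps are
\begin{equation}
\label{Laps}
j=\lfloor k/r\rfloor \quad\text{and}\quad \lfloor (k+1)/r\rfloor
\end{equation}
respectively.
If the orbit is not periodic then neither has laps, and we set $j = 0$.
So, after $x$ or $x'$, the codes continue as follows.
\begin{itemize}
\item Where $m_2$ is a switch: the switch at $m_1$, possibly a lap, the switch at $m_2$, and $j$ laps.
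\item Where $m_2$ is not a switch: the switch at $m_1$, possibly a lap, and $j$ more laps.
\end{itemize}
Let $v$ and $v'$ be these words without their final $j$ laps, all of which have colour $\kappa$.
Choose the last permutation in $v'$ so that matched ports receive the same name.
Then the remainder $u'$ is the same in both codes.

\medskip\noindent\emph{The conditions.}
Condition (E1) is clear.
The colours in $v$ and $v'$ omit $\eta$, and both words end with colour $\kappa$.
This gives (E2), as well as the last claim of the proposition.
The switch letters of $u'$ come after $m_2$, where the moments and their colours agree.
This gives (E3).

Suppose that $A\subseteq\col(u)$.
Every colour in $A$ contains $\eta$.
So neither $m_1$ nor any inner moment has its colour in $A$.
The other moments up to $m_0$ have the same colours for $T$ and $T'$.
In both codes $u$ is followed by a switch letter, at $m_0$ or at $m_1$.
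Thus the same letters of $u$ are $A$--loose.
Finally, a switch at $m_0$ is followed at the very next moment by the switch at $m_1$.
So it is $A$--loose if its colour lies in $A$.
This gives (E4).
\end{proof}

\section{Fast editing}
\label{Sec:Editing}

We now show how to perform edits in bounded time.
We use only (E1)--(E4), and the fact that an $A$--loose letter ends an $A$--stretch.

\begin{theorem}
\label{Editing}
Suppose that $w_0$ is a code and $\mu$ is a summary.
There is a machine that follows any sequence of edits starting from $w_0$, and takes bounded time for each.
Between edits the current code is factored into boundedly many pieces, and the control knows the summary of each piece.
For any edit that can be applied next, each letter of $xv$ is a piece by itself, and is held in the control.
\end{theorem}

Here an edit is given to the machine by naming the pieces $xv$ and their replacement $x'v'$.

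\subsection{Blocks}

A word $F$ is \emph{$A$--full} if $\col(F)=A$.
If $\col(F)\subseteq A$ then its \emph{height} $\height(F) = \height_A(F)$ is the largest number of disjoint $A$--full factors in it.
We have
\[
\height(F)+\height(G)\leq\height(FG)\leq\height(F)+\height(G)+1.
\]
Adding a single letter at either end raises the height by at most one.

Set $h=\max(5,|w_0|)$.
Height can be computed greedily from the left.
So we may enlarge $\mu$ to record colour sets, and all heights up to $h+10$.

\begin{definition}
We define blocks by induction on $|A|$.
An \emph{$A$--group} is a list of letters and of $B$--blocks, with $B\subsetneq A$, which spells an $A$--full word of height one.
An \emph{$A$--block} is a non-empty list of $A$--groups.
\end{definition}

The machine stores the code as a list of letters and blocks.
The entries of this list are the \emph{pieces}.
The \emph{label} of a letter is the letter itself.
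The label of a block is its summary.
The control holds the labels of the pieces.

There is one stack for each $A$.
It holds all of the $A$--groups in the code, however deeply nested, in order, with the leftmost on top.
The record of a group consists of the labels of its entries, and the label of the remainder of its block (or a flag, if nothing remains).
We change a block only when it is a piece, and only at its left end.
So the stored labels stay correct.

Between edits every $A$--stretch $F$, for every $A$, satisfies one of the following.
\begin{itemize}
\item[(I)] $F$ contains no $A$--block, and $\height(F^\circ)\leq h+4$.
\item[(II)] $F$ contains exactly one $A$--block $\beta$, and $F^\circ=\lambda\beta\rho$ with
\[
h\leq\height(\lambda)\leq h+1 \quad\text{and}\quad 1\leq\height(\rho)\leq 2.
\]
\end{itemize}
Initially every letter is a piece, and (I) holds.

\subsection{Repairs}

After an edit we restore these conditions using Algorithm~\ref{Repair}.
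There $\lambda$ always denotes the part of $F$ before its $A$--block.

\begin{algorithm}[ht]
\caption{\textsc{Repair}}
\label{Repair}
\begin{algorithmic}[1]
\Require{An $A$--stretch $F$ that is a union of pieces, with no $A$--block before it.}
\While{$F$ has an $A$--block and $\height(\lambda)<h$}
  \State Pop the first group of the block; its entries become pieces. \label{Line:pop}
\EndWhile
\If{$F$ has no $A$--block and $\height(F)\geq h+5$}
  \State Find the shortest suffix of $F$, made of pieces, with height two.
  \State Open an empty $A$--block just before this suffix. \label{Line:open}
\EndIf
\While{$F$ has a (possibly empty) $A$--block and $\height(\lambda)>h+1$}
  \State Find the shortest $A$--full suffix of $\lambda$ that is made of pieces.
  \State Push this suffix as the new first group of the block. \label{Line:push}
\EndWhile
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{Editing}]
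A trivial edit needs no action: if $A\not\subseteq\col(w)$ then all $A$--stretches have height zero.
So consider an edit from $w=uxvu'$ to $w'=ux'v'u'$.
Call a stretch of $w$ or $w'$ \emph{active} if it contains a letter of $v$ or $v'$, respectively.

\medskip\noindent\emph{Inactive stretches.}
Suppose that $F$ is an inactive $A$--stretch of either word.
There are three cases.
\begin{itemize}
\item Suppose that $F$ lies in $u'$.
By (E2) and (E3) it is a stretch of both words, with the same trunk.
\item Suppose that $F\cap u$ is $A$--full.
By (E2) and (E4) the stretch of the other word containing $F\cap u$ is inactive and has the same trunk.
This trunk lies in $u$.
\item Otherwise $F$ lies in $ux$ or $ux'$ and has height at most one.
\end{itemize}

\noindent\emph{Active stretches.}
Suppose that $F$ is an active $A$--stretch of either word.
By (E2) some colour of $A$ is missing from $u$.
So $u$ contains no $A$--full factor, and thus no $A$--block.
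By (E1), in any family of disjoint $A$--full factors of $F$, all but at most four lie in $u'$.
Recall that $h\geq 5$.
So if $F$ is a stretch of $w$ satisfying (II), then $\lambda\cap u'$ is $A$--full and the block lies in $u'$.

Combining this with the inactive cases, we find the following for every set of colours $B$.
\begin{itemize}
\item[($*$)] Every $B$--block either lies in $u$ and is followed there by a $B$--full factor, or lies in $u'$ and is preceded there by a $B$--full factor.
\end{itemize}
In particular no block meets $xv$.
So its letters are pieces, and the control replaces them by $x'v'$.

Now every inactive stretch of $w'$ satisfies (I) or (II).
Suppose that $F$ is an active $A$--stretch of $w'$.
By (E2), either $F\cap u'$ is empty or it is the part in $u'$ of an active $A$--stretch of $w$.
So $F$ satisfies (I) or (II), except that the bounds on $\height(F^\circ)$ and $\height(\lambda)$ may fail by at most four.

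\medskip\noindent\emph{Repairing.}
There are boundedly many active stretches.
We repair them one at a time, maintaining ($*$).
Suppose that a $B$--block meets $F$.
By ($*$) the stretch $F$ contains a $B$--full factor.
So $B\subseteq A$, and the block lies in $F$.
Thus $F$ is a union of pieces, and the control can identify it.
Its $A$--block, if any, is one of these pieces.
The others are letters or have height zero.
No $A$--block comes before $F$.
So Algorithm~\ref{Repair} applies, and it uses only the top of the stack for $A$.

Extending a suffix by one of these other pieces raises its height by at most one.
So the suffixes requested by the algorithm exist, and those pushed have height one.
Line~\ref{Line:pop} raises $\height(\lambda)$ by one or two.
Line~\ref{Line:push} lowers it by one or two.
After Line~\ref{Line:open} we have $\height(\lambda)\geq h+2$, so the new block does not stay empty.
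Its $\rho$ is a word of height two, possibly with the last letter removed.
Thus, after boundedly many operations, $F$ satisfies (I) or (II).

If $F$ ends up with a block then $\height(\lambda)\geq h$, so ($*$) still holds.
No other block has changed.

\medskip\noindent\emph{Counting pieces.}
At all times, including during repairs, removing the $A$--block from an $A$--stretch leaves at most two factors, each of height at most $h+9$.
Cutting greedily, each of these is made of at most $h+9$ letters and $h+10$ factors with fewer than $|A|$ colours.
The block itself lies in a single piece.
So, by induction, a factor with at most $i$ colours meets at most $K_i$ pieces, where
\[
K_0=0 \quad\text{and}\quad K_i=1+2(h+10)(K_{i-1}+1).
\]
Thus the number of pieces is bounded.
Groups are made out of pieces, so they have boundedly many entries.
Hence the control and the stack alphabets are finite.
\end{proof}

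\subsection{Tracking an arc}

\begin{proof}[Proof of Theorem~\ref{Tracking}]
Let $T_0$ be the triangulation dual to $\Lambda$.
Make $\gamma$ normal, choose centres, and choose a code $w_0$.
For each generator $f$ fix a sequence of flips from $T_0$ to $f^{-1}(T_0)$.

Set $\phi_n=f_n\circ\cdots\circ f_1$.
After $n$ letters the machine holds a code for an adapted triangulation isotopic to $\phi_n^{-1}(T_0)$.
The control holds its initial state, and the identification of its ports with those of $T_0$ given by $\phi_n$.
On reading $f$ the machine performs the image under $\phi_n^{-1}$ of the sequence for $f$.
This ends at $\phi_n^{-1}f^{-1}(T_0)$, as required.

We store the code using Theorem~\ref{Editing}.
We choose $\mu$ to record the action of a word on states, its colour set, its first $2L+2$ letters, its first switch letter, and its last letter.
We must check that the control can find the edit of Proposition~\ref{Flip}.

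The initial state gives $\eta$.
If every colour contains $\eta$ then the edit is trivial.
Otherwise the first piece with a colour omitting $\eta$ is the switch letter at $m_1$.
The control knows the state at each boundary between pieces, and the letters near that boundary.
So it can simulate the steps around $m_1$.
This tells it whether $m_0$ and $m_2$ are switches, and gives the states at all three moments.
In particular it locates the end of $u$.
For either kind of edit, Remark~\ref{Initial} now gives the initial state of $T'$.

Applying $\mu(u)$ to this new initial state, and stepping to the current port of $m_0$, gives the state for $T'$ at $m_0$.
The next three turns are known.
So the control can compute the new switch letters, their colours, the final permutation, and any lap between the switches at $m_1$ and $m_2$.
The two numbers in~\eqref{Laps} differ exactly when one further step, from the end of the run, returns to the current port of $s$.
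The port at the end of the run is named by the next switch letter.
If there is no such letter then the run ends at $\bdy X$ and has no laps.
Thus the control knows both $xv$ and $x'v'$.

So each flip, and hence each generator, takes bounded time.
The path of $\gamma$ with respect to $\phi_n^{-1}(T_0)$ is the path of $\phi_n(\gamma)$ with respect to $T_0$.
By Lemma~\ref{Prefix} the control knows its first $L$ edges.
\end{proof}

Together with Section~\ref{Sec:Reduction}, this completes the proof of Theorem~\ref{WordProblem}.

\section{Remarks and questions}

\begin{remark}
\label{Size}
By storing several stack symbols in each tape cell, we may assume that the machine takes exactly one step per input letter.
All of the dependence on $S$ is then in the size of the machine, which is large.
The colours are hyperplanes of $H$, so their number is exponential in $|\chi(S)|$, and we use a stack for every set of colours.
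Thus Theorem~\ref{WordProblem} does not replace the algorithm of~\cite{BS} when the surface is part of the input.
\end{remark}

\begin{remark}
We never compute coordinates for a curve.
So our method does not affect the bounds in~\cite{BS} for intersection numbers or for curve shortening, where the input is given in binary.
\end{remark}

\begin{question}
Is there a single algorithm, taking both $S$ and a word in standard generators as input, whose running time is linear in $n$ and polynomial in $|\chi(S)|$?
\end{question}

The simplicity of $\gamma$ is what keeps the number of corridors bounded.
There is no evident substitute for it in a free group.

\begin{question}
Can the word problem for $\mathrm{Out}(F_r)$ be solved in linear time when $r\geq 3$?
\end{question}

\begin{thebibliography}{99}

\bibitem{BS}
M.~C. Bell and S.~Schleimer.
The word problem for the mapping class group in quasi-linear time.
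arXiv:2511.02459, 2025.

\bibitem{BH}
M.~R. Bridson and A.~Haefliger.
\emph{Metric spaces of non-positive curvature}.
Springer, 1999.

\bibitem{CGW}
J.~Crisp, E.~Godelle, and B.~Wiest.
The conjugacy problem in subgroups of right-angled Artin groups.
\emph{J. Topol.}, 2:442--460, 2009.

\bibitem{Dehn}
M.~Dehn.
Die Gruppe der Abbildungsklassen.
\emph{Acta Math.}, 69:135--206, 1938.

\bibitem{Dynnikov}
I.~Dynnikov.
Counting intersections of normal curves.
\emph{J. Algebra}, 607:181--231, 2022.

\bibitem{Epstein}
D.~B.~A. Epstein.
Curves on $2$-manifolds and isotopies.
\emph{Acta Math.}, 115:83--107, 1966.

\bibitem{Farb}
B.~Farb.
Some problems on mapping class groups and moduli space.
In \emph{Problems on mapping class groups and related topics}, Proc. Sympos. Pure Math.~74, pages 11--55. Amer. Math. Soc., 2006.

\bibitem{FM}
B.~Farb and D.~Margalit.
\emph{A primer on mapping class groups}.
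Princeton University Press, 2012.

\bibitem{FST}
S.~Fomin, M.~Shapiro, and D.~Thurston.
Cluster algebras and triangulated surfaces. Part I: Cluster complexes.
\emph{Acta Math.}, 201:83--146, 2008.

\bibitem{Hatcher}
A.~Hatcher.
On triangulations of surfaces.
\emph{Topology Appl.}, 40:189--194, 1991.

\bibitem{Holt}
D.~F. Holt.
Word-hyperbolic groups have real-time word problem.
\emph{Internat. J. Algebra Comput.}, 10:221--227, 2000.

\bibitem{HoltRees}
D.~F. Holt and S.~Rees.
Solving the word problem in real time.
\emph{J. London Math. Soc. (2)}, 63:623--639, 2001.

\bibitem{Mosher}
L.~Mosher.
Mapping class groups are automatic.
\emph{Ann. of Math. (2)}, 142:303--384, 1995.

\bibitem{MosherGuide}
L.~Mosher.
A user's guide to the mapping class group: once punctured surfaces.
arXiv:math/9409209, 1994.

\bibitem{OpenAI}
OpenAI.
Integer multiplication below $n\log n$.
Preprint, \texttt{github.com/openai/math}, 2026.

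\bibitem{Simon}
I.~Simon.
Factorization forests of finite height.
\emph{Theoret. Comput. Sci.}, 72:65--94, 1990.

\bibitem{Zorich}
A.~Zorich.
Finite Gauss measure on the space of interval exchange transformations. Lyapunov exponents.
\emph{Ann. Inst. Fourier}, 46:325--370, 1996.

\end{thebibliography}

\end{document}
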